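\documentclass[aps,prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{An Optimal Multistage Strategy of Quantum-State Estimation\\ for Achieving the Cram\'er-Rao Rate Uniformly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how closely the Bures error of quantum-state estimation can follow the {\it Cram\'er-Rao bound}, for all states at once, when $N$ copies are measured individually in $K$ adaptive stages. For states of rank at most $r$ in dimension $d$, the smallest worst-case error is $(dr^2/N)^{1-2^{-K}}$, up to universal constants, whenever $r\ge3(K+1)$ and $N\ge dr^2$. The error decreases as $1/N$ if and only if $K\ge r$, so two qubits require exactly four stages. A new strategy attains the optimal order $dr^2/N$ in $O(\log\log N)$ stages without knowing the rank. It removes the logarithmic factors from the best previous error bounds and uses exponentially fewer stages.
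\end{abstract}

\maketitle

Every estimate of a quantum state is built from finitely many copies, and its accuracy is limited by the {\it Cram\'er-Rao (CR) inequality}. This limit is hardest to reach for the nearly rank-deficient states at which most experiments aim, because the Bures distance is very sensitive to small eigenvalues. Usami {\it et al.}~\cite{Usami} met this difficulty in two-photon tomography. For the states they prepared, the errors approached the CR bound of their measurement once the rank was selected by {\it Akaike's information criterion (AIC)}~\cite{Akaike,GKD}. A guarantee for all states at once is more demanding. For rank $r$ in dimension $d$, fixed single-copy measurements need $dr^2/\epsilon^2$ copies, up to a logarithm, to reach infidelity $\epsilon$~\cite{Haah}. For one qubit, two adaptive stages restore the $1/\epsilon$ scaling~\cite{Mahler,AG,FO}. In general dimension, the best results known to us are those of Chen {\it et al.}~\cite{Chen}, who use $O(dr^2\epsilon^{-1}\log^2(r/\epsilon))$ copies, and of Flammia and O'Donnell~\cite{FO}, who obtain a similar bound for the relative entropy. Both use logarithmically many stages. Nayak and Zhou~\cite{NZ} showed that order $dr^2/\epsilon$ copies are necessary even with unlimited adaptivity.

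In this article, we close this logarithmic gap and find how the error depends on the number of stages. We first prove lower bounds for arbitrary single-copy measurements. They show that neither rank selection nor two-stage adaptation can in general follow the CR bound uniformly. We then construct a strategy that matches the lower bounds, and equip it with a rank criterion that selects the {\it next measurement}. All results hold at finite $N$. A similar trade-off between stages and accuracy was recently found for Gaussian measurements on bosonic Gaussian states~\cite{CGYZ}; the sources of our techniques are listed in~\cite{note_credit}.

The setting is as follows. We receive $N$ copies of a state $\rho$ of rank at most $r$ in dimension $d\ge2$, and measure each copy by an arbitrary positive operator-valued measure (POVM). A {\it $K$-stage strategy} handles the copies in $K$ batches. The size of a batch and its POVMs may depend on random numbers and on the outcomes of earlier batches. Fixed settings followed by any data processing, as in Ref.~\cite{Usami}, correspond to $K=1$. As in that work, the error of an estimate $\hat\rho$ is the (squared) Bures distance~\cite{note_bures},
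\begin{equation}
B(\rho,\hat\rho)=2\Bigl(1-\Tr\sqrt{\sqrt\rho\,\hat\rho\sqrt\rho}\Bigr).
\end{equation}
Let $R_K$ be the infimum, over $K$-stage strategies, of the largest average error $\E B(\rho,\hat\rho)$ among states of rank at most $r$. We write
\begin{equation}
x=dr^2/N,\qquad \gamma=1-2^{-K},
\end{equation}
and assume $x\le1$. The Gill-Massar form of the CR bound for single-copy measurements~\cite{GM} is $(2dr-r^2-1)^2/[4(d-1)N]$, which is of order $x$. Below, $c$ and $C$ are positive universal constants whose values may change, and $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ are the operator (or vector), Hilbert-Schmidt, and trace norms. The sum of all but the $k$ largest eigenvalues of $\rho$ is denoted by $\tau_k(\rho)$.

Our main result consists of the lower bounds
\begin{align}
R_K&\ge c\,x^\gamma &&\text{if } r\ge3(K+1),\label{low1}\\
R_K&\ge c_K\,(x/\ln^2N)^\gamma &&\text{if } r>K,\label{low2}
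\end{align}
where $c_K>0$ depends only on $K$, and the upper bounds
\begin{align}
R_K&\le C\,x^\gamma &&\text{for all } K,\label{up1}\\
R_K&\le C\,r^2x &&\text{if } K\ge r,\label{up2}\\
R_K&\le C\,x &&\text{if } K\ge r+\lceil\log_2\log_2 2r\rceil.\label{up3}
\end{align}
Moreover, a strategy with $\lceil\log_2\log_2(4N/d)\rceil$ stages that is told nothing about the rank satisfies, for every state,
\begin{equation}
\E B(\rho,\hat\rho)\le\min_{1\le k\le d}\Bigl[C\,\frac{dk^2}{N}+9\,\tau_k(\rho)\Bigr].\label{oracle}
\end{equation}

Since $R_K\ge cx$ for every $K$~\cite{NZ}, the optimal number of copies for error $\epsilon$ is of order $dr^2/\epsilon$. By Eqs.~(\ref{low1}), (\ref{up1}), and (\ref{up3}), the number of stages needed for this is of order $\min\{r,\log\log(4/x)\}$. For fixed $d$ and $r$, Eqs.~(\ref{low2}) and (\ref{up2}) show that $NR_K$ stays bounded {\it if and only if} $K\ge r$. For two qubits ($d=r=4$), the best worst-case errors with one, two, and three stages are thus $N^{-1/2}$, $N^{-3/4}$, and $N^{-7/8}$, up to logarithms, and four stages give $N^{-1}$. The hardest states depend on $N$, so there is no conflict with $1/N$ behavior at each fixed state~\cite{Usami,Xiao}.

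We begin with the lower bounds. The idea is to use a hierarchy of ever weaker components, each of which is masked by the shot noise of the preceding one until that one has been located. Draw $\rho=A/Z$ at random, with
\begin{equation}
A=\sum_{k=0}^K\lambda_kG_kG_k^\dagger,\quad Z=\Tr A,\quad\lambda_k=\frac{\mu_k}{dm_k}.\label{prior}
\end{equation}
The $G_k$ are independent $d\times m_k$ complex matrices. For $k\ge1$ their density is proportional to $e^{-\|G_k\|_2^2}$, while $G_0$ is uniform on the sphere $\|G_0\|_2^2=dm_0$. The weights are
\begin{equation}
\mu_0=1,\quad\mu_k=\sqrt{\frac{x_k\mu_{k-1}}{32H}},\quad x_k=\frac{dm_k^2}{N},\label{weights}
\end{equation}
so that $Z\ge1$. If $r\ge3(K+1)$, we take $m_k=2+\lfloor2^{k-K}r/6\rfloor$, $H=H_0$, and $\kappa=6$. If $K<r<3(K+1)$, we take $m_k=1$, $H=H_0\ln^2N$, and $\kappa=K+1$. The constant $H_0\ge1$ will depend only on $\kappa$. In both cases $N\ge8$ and $\sum_km_k\le r$, and $d'=d-\sum_{k<K}m_k$ satisfies $d'\ge m_K$ and $d'\ge d/\kappa$.

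Solving Eq.~(\ref{weights}) gives
\begin{equation}
\mu_K=\prod_{j=1}^K\Bigl(\frac{x_{K+1-j}}{32H}\Bigr)^{2^{-j}}\le H_0^{-1/2}.
\end{equation}
In the first case $x_{K+1-j}\ge4^{1-j}x/36$, so $\mu_K\ge cx^\gamma/H_0$. In the second, $\mu_K=[x/(32r^2H)]^\gamma$. It therefore suffices to prove $R_K\ge c(\kappa)\mu_K$. If $\mu_K<x_K$, this follows from $R_K\ge cx$~\cite{note_unlimited}, so we assume $\mu_K\ge x_K$. The ratios $q_k=\mu_{k-1}/\mu_k=32H\mu_k/x_k$ satisfy $q_{k+1}^2=32H\mu_k/x_{k+1}\le q_k$, and hence
\begin{equation}
q_1\ge q_2\ge\dots\ge q_K\ge32.\label{ratios}
\end{equation}

We now follow the Fisher information through the stages. We may grant the experimenter $N$ copies in every stage. We may also take each POVM in the form $uu^\dagger M(du)$, where $M$ is a measure on unit vectors with $\int uu^\dagger M(du)=I$~\cite{note_score}. Let $S_{kl}$ be the gradient, with respect to $G_k$, of the log-likelihood of the first $l$ stages. It is a $d\times m_k$ matrix, complex entries being regarded as pairs of real ones. Averaging over both the state and the data, define
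\begin{equation}
\E\|S_{kl}\|_2^2=4dm_k\,\theta_{kl},
\end{equation}
with $\theta_{k0}=0$ for all $k\ge0$. Fix $l<k$, and put $y=G_l^\dagger u$ and $z=G_k^\dagger u$. One copy in stage $l+1$ adds to $\E\|S_{kl}\|_2^2$ at most~\cite{note_score}
\begin{equation}
\E\int\frac{4\lambda_k^2\|z\|^2}{\lambda_l\|y\|^2+\lambda_k\|z\|^2}\,M(du).\label{onecopy}
\end{equation}
The measure $M$ depends on the earlier data. We must show that these data reveal few directions $u$ in which $z$ is large or $y$ is small.

Both facts follow from integration by parts. Let $\E'$ be the average conditional on the data of the first $l$ stages and on all the matrices except $G_k$. The shift $G_k\to G_k+ua^\dagger$ changes $z$ by $a$. Hence, for the vector fields $\varphi$ on $\mathbb R^{2m_k}$ used below,
\begin{equation}
\E'\operatorname{div}\varphi(z)=-\E'\bigl[\varphi(z)\cdot(S_{kl}^\dagger u-2z)\bigr].\label{parts}
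\end{equation}
Take $\varphi(z)=z$, and write $f=\E'\|z\|^2$ and $J=\E'\|S_{kl}^\dagger u\|^2$. Then $f\le m_k+\frac12\sqrt{fJ}$, so $f\le2m_k+J/4$. The integrand of Eq.~(\ref{onecopy}) is concave and increasing in $\|z\|^2$. By Jensen's inequality, its conditional average is at most
\begin{equation}
\frac{8m_k\lambda_k^2}{\lambda_lw}+\frac{\lambda_kJ}{2m_k},\qquad w=\|y\|^2+\frac{2m_k\lambda_k}{\lambda_l}.\label{split}
\end{equation}
For the second term, completeness of the POVM gives $\E\int J\,M(du)=4dm_k\theta_{kl}$.

For the first term, suppose that $l\ge1$ and $m_l\ge2$, and apply Eq.~(\ref{parts}) to $G_l$ in place of $G_k$, with $\varphi(y)=y/w$. Since $\operatorname{div}\varphi\ge(2m_l-2)/w\ge m_l/w$ and $\|\varphi\|^2\le1/w$, the Cauchy-Schwarz inequality yields {\it Hardy's inequality},
\begin{equation}
\E'\frac1w\le\frac{J'}{m_l^2},\qquad J'=\E'\|(S_{ll}-2G_l)^\dagger u\|^2 .
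\end{equation}
The score $S_{ll}$ has mean zero for given matrices, so $\E\int J'M(du)=4dm_l(1+\theta_{ll})$. Thus
\begin{equation}
\E\int\frac{M(du)}{w}\le\frac{4dH}{m_l}(1+\theta_{ll}).\label{hardy}
\end{equation}
This bound also holds when $m_l=1$ or $l=0$~\cite{note_hardy}. Summing Eq.~(\ref{split}) over the $N$ copies and using Eq.~(\ref{weights}), we obtain
\begin{equation}
\theta_{k,l+1}\le\Bigl(1+\frac{q_k}{64H}\Bigr)\theta_{kl}+\frac{\mu_{k-1}}{4\mu_l}(1+\theta_{ll}).\label{recursion}
\end{equation}
For $1\le l<k$, Eq.~(\ref{ratios}) bounds the first factor by $q_l/2=\mu_{l-1}/(2\mu_l)$. Induction on $l$ then gives $\theta_{kl}\le\mu_{k-1}/\mu_{l-1}$ for all $1\le l\le k$. In particular, $\theta_{KK}\le1$.

It remains to convert this into an error. Write $m=m_K$. Let $\mathbb P$ be the joint law of the matrices and the data, and let $\mathbb Q$ be obtained from it by replacing $G_K$ with an independent copy. The Gaussian logarithmic Sobolev inequality~\cite{Gross}, applied to the conditional law of $G_K$, bounds their relative entropy by $\frac14\E\|S_{KK}\|_2^2\le dm$. By data processing, every event $\mathcal E$ therefore obeys
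\begin{equation}
\mathbb P(\mathcal E)\ln[1/\mathbb Q(\mathcal E)]\le dm+\ln2.\label{fano}
\end{equation}
Let $\Pi$ be the projector, almost surely of rank $d'$, onto the orthogonal complement of the columns of $G_0,\dots,G_{K-1}$. Put $X=\Pi G_K$, $Z_0=Z-\lambda_K\|G_K\|_2^2$, and $\Omega=(Z_0/\lambda_K)\Pi\hat\rho\Pi$. For $0<\varepsilon<1$, let $\mathcal E$ be the event
\begin{equation}
\|X\|_2^2\le9dm,\qquad B(XX^\dagger,\Omega)\le25\varepsilon^2dm.
\end{equation}
Under $\mathbb Q$, and given $\Pi$ and $\Omega$, $X$ is a standard Gaussian $d'\times m$ matrix. Consequently $\mathbb Q(\mathcal E)\le(C\kappa\varepsilon)^{d'm}$~\cite{note_ball}. By Eq.~(\ref{fano}), we can fix $\varepsilon=\varepsilon(\kappa)$ so that $\mathbb P(\mathcal E)\le1/4$. We then set $H_0=(27/\varepsilon)^2$.

Suppose that $Z_0\le16$, $\|G_K\|_2^2\le9dm$, and $B(\rho,\hat\rho)\le\varepsilon^2\mu_K$. In the metric $\sqrt B$, the matrix $(Z_0/\lambda_K)\Pi\rho\Pi=(Z_0/Z)XX^\dagger$ is then within $4\varepsilon\sqrt{dm}$ of $\Omega$. Since $1-\sqrt{Z_0/Z}\le9\mu_K$, it is also within $27\mu_K\sqrt{dm}\le\varepsilon\sqrt{dm}$ of $XX^\dagger$. Hence $\mathcal E$ occurs. As $\E Z_0\le2$, Markov's inequality shows that the first two conditions fail with probabilities at most $1/8$ and $1/9$. The third therefore fails with probability at least $1-\frac14-\frac18-\frac19>\frac12$. This gives $R_K\ge\varepsilon^2\mu_K/2$ and proves Eqs.~(\ref{low1}) and (\ref{low2}).

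Next we describe the new strategy. One stage takes the previous estimate $\sigma$, an integer $1\le s\le d$, and $2n$ copies. Let $|1\rangle,\dots,|d\rangle$ be eigenvectors of $\sigma$ with eigenvalues $\sigma_1\ge\dots\ge\sigma_d$. Define the filters $\Lambda_0=Q=\sum_{j>s}|j\rangle\langle j|$ and
\begin{equation}
\Lambda_i=|i\rangle\langle i|+\frac1{\sqrt s}\sum_{j>i}|j\rangle\langle j|\qquad(1\le i\le s).
\end{equation}
They satisfy $\sum_{i=0}^s\Lambda_i^2\le2I$. We measure the POVM with elements $\frac12\Lambda_igg^\dagger\Lambda_i\,\pi^{-d}e^{-\|g\|^2}dg$, $g\in\mathbb C^d$, completed by a null outcome. The label $i$ occurs with probability $w_i/2$, where $w_i=\Tr\Lambda_i\rho\Lambda_i$.

From the first $n$ copies we form $Y^{(i)}=\frac2n\sum(gg^\dagger-I)$, summed over the outcomes with label $i$. Its mean is $\Lambda_i\rho\Lambda_i$. Define a Hermitian matrix $Y$ by $QYQ=QY^{(0)}Q$ and, for $i\le s$ and $j>i$, by $Y_{ii}=Y^{(i)}_{ii}$ and $Y_{ij}=\sqrt s\,Y^{(i)}_{ij}$. The noise $\Xi=Y-\rho$ satisfies~\cite{note_moments}
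\begin{gather}
\E|\Xi_{ij}|^2\le6sw_i/n\qquad(i\le s,\ j\ge i),\label{noise1}\\
\E\bigl[\|Q\Xi Q\|^2+(\Tr Q\Xi Q)^2\bigr]\le C\Bigl(\frac{dw_0}n+\frac{d^2}{n^2}\Bigr).\label{noise2}
\end{gather}
From the other $n$ copies we record only the number $\nu_i$ of outcomes with label $i$, and set $a_i=2(\nu_i+d)/n$. The new estimate $\hat\rho$ is a density matrix that minimizes the convex function $\Phi(Y-\hat\rho)$, where
\begin{equation}
\Phi(\Delta)^2=\sum_{i=1}^s\sum_{j=i}^d\frac{|\Delta_{ij}|^2}{s^2a_i}+\frac{\|Q\Delta Q\|^2+(\Tr Q\Delta Q)^2}{a_0}.
\end{equation}

Such a stage replaces the error by its geometric mean with the CR scale. Precisely, let $N'$ copies be available, let $n=\lfloor N'/2\rfloor$, and write $\delta=B(\rho,\sigma)$ and $t=\tau_s(\sigma)$. For every state $\rho$ and every $1\le k\le d$,
\begin{equation}
\E B(\rho,\hat\rho)\le C_0\bigl[\chi+\sqrt{\chi(\delta+t)}\bigr]+4\tau_k(\rho),\label{stage}
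\end{equation}
where $\chi=d(k+s)^2/N'$ and $C_0\ge1$ is universal.

To prove this we may assume $n\ge1$, since otherwise $\chi>2\ge B$ and any estimate will do. The binomial law gives $\E[w_i/a_i]\le1$ and $\E(a_i-2w_i)_+\le3d/n$~\cite{note_moments}. The $a_i$ are independent of $\Xi$, and $a_0\ge2d/n$, so Eqs.~(\ref{noise1}) and (\ref{noise2}) imply $\E\Phi(\Xi)^2\le Cd/n$. Put $\Delta=\hat\rho-\rho$ and $\phi=\Phi(\Delta)$. Because $\Phi$ is a norm and $\hat\rho$ is a minimizer, $\phi\le2\Phi(\Xi)$. Thus $\E\phi^2\le Cd/n$.

The usual quadratic expansion of $B=B(\rho,\hat\rho)$ fails near the boundary, so we use an exact linear expression. There is an orthonormal basis $\{|e\rangle\}$ in which the diagonal entries $p_e$ of $\rho$ and $\hat p_e$ of $\hat\rho$ satisfy $\sum_e(\sqrt{\hat p_e}-\sqrt{p_e})^2=B$~\cite{FC}. Let $L$ be diagonal in this basis, with entries $(\sqrt{\hat p_e}-\sqrt{p_e})/(\sqrt{\hat p_e}+\sqrt{p_e})$ and $0/0=0$. Then
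\begin{equation}
\Tr L\Delta=B,\qquad\Tr\rho L^2\le B,\qquad\|L\|\le1.
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}
\Tr L(\Delta-Q\Delta Q)\le2s\phi\Bigl[\sum_{i=1}^sa_i(L^2)_{ii}\Bigr]^{1/2}.\label{outer}
\end{equation}
Since $-Q\Delta Q\le Q\rho Q$, the $j$th largest eigenvalue of $-Q\Delta Q$ is at most that of $\rho$. Its positive eigenvalues thus sum to at most $k\|Q\Delta Q\|+\tau_k(\rho)$, and
\begin{equation}
\Tr LQ\Delta Q\le\|Q\Delta Q\|_1\le(2k+1)\phi\sqrt{a_0}+2\tau_k(\rho).\label{inner}
\end{equation}

To bound the weights, write $\rho=TT^\dagger$ and $\sigma=T'T'^\dagger$ with $\|T-T'\|_2^2=\delta$. The numbers $\delta_i=\|\Lambda_i(T-T')\|_2^2$ sum to at most $2\delta$. The ordering of the $\sigma_j$ gives
\begin{equation}
w_0\le2t+2\delta_0,\qquad w_i\le4\sigma_i+2t/s+2\delta_i\quad(i\ge1).
\end{equation}
Also $(L^2)_{ii}\le1$ and $\Tr\sigma L^2=\|LT'\|_2^2\le2B+2\delta$. Hence both $a_0$ and the sum in Eq.~(\ref{outer}) are at most $C(B+\delta+t+\xi)$, where $\xi=\sum_{i=0}^s(a_i-2w_i)_+$. Adding Eqs.~(\ref{outer}) and (\ref{inner}), and absorbing $\sqrt B$ and $\sqrt\xi$ by the arithmetic-geometric mean inequality, we find
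\begin{equation}
B\le C(k+s)^2\phi^2+C(k+s)\phi\sqrt{\delta+t}+\xi+4\tau_k(\rho).
\end{equation}
Averaging, with $\E\xi\le3d(s+1)/n$, proves Eq.~(\ref{stage}).

We now chain $K$ stages, giving stage $l$ the budget $N_l=2^{l-K-1}N$. Let $D_l$ be the average error after stage $l$, and suppose that the initial estimate has average error at most $D$. Any state will do for $D=2$. For $\eta>0$, define
\begin{equation}
\eta_l=2^{K+1-l}\eta,\quad\beta_0=\max\{D,\eta_1\},\quad\beta_l=\sqrt{\eta_l\beta_{l-1}}.
\end{equation}
By induction, $\beta_{l-1}\ge\eta_l$. Since $\prod_{j\ge1}2^{j2^{-j}}=4$ and $2^{K2^{-K}}\le2$,
\begin{equation}
\beta_K\le8\,\eta^\gamma\max\{D,\eta\}^{1-\gamma}.\label{beta}
\end{equation}
Dividing the copies among the stages thus costs no factor that grows with $K$.

If $r$ is known, we take $s=k=r$ in every stage, so that $\tau_k(\rho)=0$ and $t\le\delta$. Choose $\eta=24C_0^2x$, so that $\eta_l=6C_0^2\chi$ in stage $l$. If $D_{l-1}\le\beta_{l-1}$, then Eq.~(\ref{stage}) and Jensen's inequality give
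\begin{equation}
D_l\le C_0(1+\sqrt2)\sqrt{\chi\beta_{l-1}}\le\beta_l .
\end{equation}
Equation~(\ref{beta}) with $D=2$ now proves Eq.~(\ref{up1}).

If the rank is unknown, we take $\eta=256C_0^2d/N$ and $D=2$, and in stage $l$ choose the $s$ that minimizes
\begin{equation}
\tau_s(\sigma)+\beta_{l-1}s^2.\label{criterion}
\end{equation}
Like the AIC, this criterion weighs the misfit of a rank-$s$ model against its size. Its role is different, however: it selects the filters, and the fit itself remains unrestricted. Fix any $k$, and write $\tau=\tau_k(\rho)$ and $W=\beta_{l-1}k^2+\delta+\tau$. Minimality gives $t+\beta_{l-1}s^2\le\beta_{l-1}k^2+2\delta+2\tau$~\cite{note_bures}. Therefore $(k+s)^2\le4W/\beta_{l-1}$ and $\delta+t\le3W$. As $d/N_l\le\beta_{l-1}$, Eq.~(\ref{stage}) yields
\begin{equation}
D_l\le\frac12\sqrt{\frac{\eta_l}{\beta_{l-1}}}\,\bigl(\beta_{l-1}k^2+D_{l-1}+\tau\bigr)+4\tau.
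\end{equation}
The prefactor is at most $1/2$, so $D_l\le\beta_lk^2+9\tau$ by induction. For $K=\lceil\log_2\log_2(4N/d)\rceil$, Eq.~(\ref{beta}) gives $\beta_K\le Cd/N$. This proves Eq.~(\ref{oracle}).

When the rank is small, it is faster to remove one direction per stage. Set $Q_1=I$ and $n=\lfloor N/r\rfloor$. In stage $l=1,\dots,r$, measure $n$ copies with the single filter $\Lambda_0=Q_l$. This gives an estimate $Y_l=Q_lY^{(0)}Q_l$ of $\rho_l=Q_l\rho Q_l$. Let $v_l$ be a top unit eigenvector of $Y_l$ within the range of $Q_l$, let $\hat c_l$ be the positive part of its eigenvalue, and set $Q_{l+1}=Q_l-v_lv_l^\dagger$. The final estimate is $\hat\omega=\sum_l\hat c_lv_lv_l^\dagger$, normalized (or any state if $\hat\omega=0$).

For the analysis, put $p_l=\|\rho_l\|$, $z_l=\|Y_l-\rho_l\|$, and $\zeta_l=\min\{z_l,z_l^2/p_l\}$, with $0/0=0$. We have $\Tr\rho_l\le rp_l$. Applying Eq.~(\ref{noise2}) to $z_l^2/p_l$ if $p_l\ge d/n$, and to $z_l$ otherwise, gives $\E\zeta_l\le Cdr/n$. Let $c_l=v_l^\dagger\rho v_l$ and $h_l=Q_{l+1}\rho v_l/\sqrt{c_l}$. Then $c_l\ge p_l-2z_l$ and $|\hat c_l-c_l|\le z_l$. Moreover, $\|h_l\|^2\le\min\{p_l,z_l^2/c_l\}$, because $\rho_l^2\le p_l\rho_l$ and $Q_{l+1}Y_lv_l=0$. If $z_l<p_l/3$, then $c_l>p_l/3$ and $\zeta_l=z_l^2/p_l$; otherwise $p_l\le3z_l\le9\zeta_l$. In either case,
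\begin{equation}
\begin{gathered}
\|h_l\|^2\le9\zeta_l,\qquad(\sqrt{\hat c_l}-\sqrt{c_l})^2\le3\zeta_l,\\
p_l\le3c_l+9\zeta_l.
\end{gathered}\label{peel}
\end{equation}

Define $\omega_l=\rho_l+\sum_{j<l}c_jv_jv_j^\dagger$, so that $\omega_1=\rho$. The Schur complement $\rho_{l+1}-h_lh_l^\dagger$ is positive semidefinite; call its square root $V$. The block matrices $[\sqrt{c_l}v_l+h_l,\,0,\,V]$ and $[\sqrt{c_l}v_l,\,h_l,\,V]$ are factors of $\rho_l$ and of $c_lv_lv_l^\dagger+\rho_{l+1}$, respectively. Hence $B(\omega_l,\omega_{l+1})\le2\|h_l\|^2$. With $\zeta=\sum_l\zeta_l$, the triangle inequality and the rank of $\rho$ give
\begin{equation}
\tau_r(\omega_{r+1})\le B(\rho,\omega_{r+1})\le18r\zeta.
\end{equation}
The spectrum of $\omega_{r+1}$ consists of $c_1,\dots,c_r$ and the eigenvalues of the block $\rho_{r+1}$. Each of the latter that is among the $r$ largest displaces a distinct $c_l$ into the tail, and is at most $p_{r+1}\le p_l\le3c_l+9\zeta_l$. Thus $\Tr\rho_{r+1}\le3\tau_r(\omega_{r+1})+9\zeta$, and Eq.~(\ref{peel}) gives $B(\omega_{r+1},\hat\omega)\le66r\zeta$. Normalization costs at most a factor of four~\cite{note_bures}. The average error is therefore at most $Cr\,\E\zeta\le Cr^2x$, which is Eq.~(\ref{up2}). Now start the known-rank strategy from this estimate, giving half of the copies to each part. Equation~(\ref{beta}), with $D=Cr^2x$ and $\lceil\log_2\log_22r\rceil$ further stages, gives Eq.~(\ref{up3}).

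Finally, the uniform guarantee need not spoil the sharp constant that another strategy may achieve at a particular state. Let $0<\alpha<1$, and let $\tilde\rho$ be the output of any strategy on $(1-\alpha)N$ copies, for example the minimum-AIC estimate of Ref.~\cite{Usami}. On the remaining copies, run our strategy three times in parallel, each run having average error at most $Cx/\alpha$. Let $\rho_*$ be a member of the closest pair of outputs, and let $B_*=B(\rho,\rho_*)$. If two runs have error at most $b$, then $B_*\le9b$. Hence $\Pr(B_*>b)\le C[x/(\alpha b)]^2$ for all $b>0$. Report $\tilde\rho$ if $B(\tilde\rho,\rho_*)\le4b$, and $\rho_*$ otherwise. By the triangle inequality, the error is at most $2B_*+8b$, and also at most $B(\rho,\tilde\rho)+B_*\mathbf 1[B_*>b]$. Taking $b=Cx/\alpha^3$, we obtain for every state of rank at most $r$
\begin{equation}
\E B(\rho,\hat\rho)\le\min\bigl\{\E B(\rho,\tilde\rho)+\alpha x,\ Cx/\alpha^3\bigr\}.
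\end{equation}
Wherever $\tilde\rho$ asymptotically attains its CR bound, the combined strategy does so within a factor that tends to one as $\alpha\to0$, and it keeps the optimal order everywhere else.

In conclusion, we have shown that single-copy measurements can attain the CR rate $dr^2/N$ for all states at once, with no logarithmic loss and no knowledge of the rank. With $K$ stages and $r>K$ the best exponent is $1-2^{-K}$, and exactly $r$ stages are needed for $1/N$ scaling. We have not determined the sharp worst-case constant, and a logarithmic gap remains for $K<r<3(K+1)$. The lower bounds apply in particular to measurements that are separable across the photons of one copy, but the upper bounds use general POVMs on each copy.

\begin{thebibliography}{99}
\bibitem{note_unlimited}
Only $r\ge2$ is needed here, and this case also follows from our argument. Keep two components in Eq.~(\ref{prior}), with $m_0=1$, $m_1=r-1$, $\kappa=2$, and $\mu_1=x_1/H_0$. Expression~(\ref{onecopy}) is at most $4\lambda_1d$ for each of the $N$ copies, however they are adapted. The total information is then at most $4dm_1$, and the argument from Eq.~(\ref{fano}) onward gives an error of at least $c\mu_1\ge cx$.
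\bibitem{note_score}
Any POVM is refined to this form by diagonalizing its density with respect to its trace measure. The original outcome can then be simulated classically. Random numbers are counted as part of the data. An outcome $u$ has density $u^\dagger Au/Z$, and its score is $2\lambda_kuu^\dagger G_k/(u^\dagger Au)$ minus the mean $2\lambda_kG_k/Z$ of this quantity. For given matrices, the scores of successive copies are therefore martingale differences, and their variances add. Bounding each variance by the second moment, and using $Z\ge1$, gives Eq.~(\ref{onecopy}). The likelihood is smooth and bounded, with bounded gradient, so Eq.~(\ref{parts}) has no boundary terms.
\bibitem{note_ball}
Fix one matrix $X_0$ in $\mathcal E$. By~\cite{note_bures}, every other one lies within Hilbert-Schmidt distance $10\varepsilon\sqrt{dm}$ of $X_0U$ for some $m\times m$ unitary $U$. Exponentiating a net of Hermitian matrices of norm at most $\pi$ gives an operator-norm $\varepsilon$-net of the unitaries with at most $(1+2\pi/\varepsilon)^{m^2}$ elements. So $\mathcal E$ is covered by that many balls of radius $13\varepsilon\sqrt{dm}$. A ball of radius $b$ in $\mathbb C^p$ has Gaussian measure at most $b^{2p}/p!\le(eb^2/p)^p$. With $p=d'm\ge m^2$, the total is at most $[(1+2\pi/\varepsilon)\,169e\kappa\varepsilon^2]^{p}$.
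\end{thebibliography}

\end{document}
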